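\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\rk{{\rm rk}}
\def\mult{{\rm mult}}

\title{Integer distance sets away from lines and circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
 Annotation.
\end{center}

{\it \small
We prove that all but $(\log N)^{4/3+o(1)}$ points of a planar set with integer distances and diameter $N$ lie on a single line or circle.
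In particular, $n$ points with integer distances, no three on a line and no four on a circle, have diameter at least $\exp(n^{3/4-o(1)})$.
The main tool is a version of Stepanov's method in two variables which passes the square--root barrier.
}

\section{Introduction}
\label{sec:introduction}

A set $S\subseteq \R^2$ is called an {\it integer distance set} if $|a-b|$ is an integer for all $a,b\in S$.
It is in {\it general position} if no three of its points lie on a line and no four lie on a circle.
Anning and Erd\H{o}s \cite{AE} proved that an infinite integer distance set is collinear, and that there are arbitrarily large finite ones on circles.
Erd\H{o}s asked how large an integer distance set in general position can be, see \cite[D20]{Guy}.
Kreisel and Kurz \cite{KK} found such sets of seven points, and Lang's conjecture implies an absolute upper bound \cite{ABT}.
For unconditional results see \cite{Solymosi}, \cite{SdZ}, and above all the following theorem of Greenfeld, Iliopoulou and Peluse \cite{GIP}.

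\begin{theorem}
\label{t:GIP}
Let $S\subseteq [-N,N]^2$ be an integer distance set.
Then either $|S| \ll (\log N)^{O(1)}$, or all but $O((\log \log N)^2)$ points of $S$ lie on one line or circle.
\end{theorem}

Thus a polylogarithmic number of points remains after the removal of one line or circle.
We show that the exponent of the logarithm is at most $4/3+o(1)$.

\begin{theorem}
\label{t:main}
Let $\eps>0$, $N\ge 3$, and let $S \subseteq \R^2$ be an integer distance set of diameter at most $N$.
Then there is a line or a circle $C$ such that
$$
    |S\setminus C| \ll_\eps (\log N)^{4/3+\eps} \,.
$$
\end{theorem}

\begin{corollary}
\label{c:general}
An integer distance set of $n$ points in general position has diameter at least $\exp (n^{3/4-o(1)})$ as $n\to \infty$.
\end{corollary}

We do not obtain a bound independent of $N$, so the question of Erd\H{o}s in its original form remains open.

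In the coordinates $z=x+iy$, $w=x-iy$ the squared distance between two points is $(z-z')(w-w')$.
Reducing $S$ modulo a prime, we arrive at sets of the following kind.

\begin{theorem}
\label{t:ff_intro}
Let $\eps>0$, let $p$ be a prime, and let $A$ be a finite subset of $\overline{\F}_p^{\,2}$.
Suppose that $(z-z')(w-w')$ is the square of an element of $\F_p$ for all $(z,w), (z',w') \in A$.
Then some nonzero polynomial of degree $O_\eps (p^{2/5+\eps})$ vanishes on $A$.
\end{theorem}

The classical estimates for character sums show that the reduction of $S$ has $O(p)$ points, and so they give the degree $O(p^{1/2})$.
With this bound our lifting argument would put $S$ only on a curve of degree $O(\log N)$, and such a curve can be drawn through any $(\log N)^2$ points.
Theorem \ref{t:ff_intro} lowers the degree to $(\log N)^{2/3+o(1)}$.
A companion statement, Theorem \ref{t:ff}\,(ii), bounds the number of points on the components of this curve.

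Both statements are proved by Stepanov's method \cite{Stepanov}.
Hanson and Petridis \cite{HP} applied it to sumsets in multiplicative subgroups of $\F_p$, and Cochrane \cite{Cochrane} recently passed the square--root barrier in that one--dimensional problem.
We take three ideas from \cite{Cochrane}.
The first is to multiply several copies of the kernel.
The second is that a recurrence makes the derivatives of the product span a small space, even with polynomial multipliers.
The third is that one linear relation in this space produces many others by differentiation.
In our problem there are two variables, the set $A$ has no product structure, and it may lie on a curve of large genus.
What is new is a lower bound for the rank of the derivatives with any number of factors (Lemma \ref{l:growth}), and a way of treating curves by a Wronskian taken in the whole plane, so that their genus plays no role.
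Our use of determinants follows St\"ohr and Voloch \cite{SV}.
The passage from one prime back to $\C$ is the usual one in the determinant method, see \cite{HB}, \cite{Walsh}.

Section \ref{sec:definitions} contains the notation and the reduction modulo $p$.
In section \ref{sec:fr} we treat curves of small degree.
Section \ref{sec:derivatives} is devoted to the independence of derivatives, which gives Theorem \ref{t:ff_intro} and its companion in section \ref{sec:cliques}.
Theorem \ref{t:main} is proved in section \ref{sec:proof}.

\section{Notation and auxiliary results}
\label{sec:definitions}

Let $\F$ be an algebraically closed field.
For points $a=(z_a,w_a)$ and $b=(z_b,w_b)$ of $\F^2$ put
$$
    \La (a,b) = (z_a-z_b)(w_a-w_b) \,.
$$
The variable point is $x=(z,w)$.
If $\F$ has odd characteristic $p$, then we always write $t=(p-1)/2$, and we call a finite set $A\subseteq \F^2$ a {\it clique} if $\La(a,b)^t \in \{0,1\}$ for all $a,b\in A$.

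A polynomial has {\it bidegree} $(\alpha,\beta)$ if its degrees in $z$ and $w$ are $\alpha$ and $\beta$.
By its degree we mean $\alpha+\beta$.
From now on a {\it curve} is an irreducible plane curve, and its bidegree and degree are those of its equation.
For coprime polynomials $G$, $G'$ of bidegrees $(\alpha,\beta)$, $(\alpha',\beta')$, B\'ezout's theorem on ${\mathbb P}^1\times {\mathbb P}^1$ gives
\begin{equation}\label{f:Bezout}
    \sum_{a\in \F^2} \mult_a G \cdot \mult_a G' \le \alpha \beta' + \alpha' \beta \,.
\end{equation}

Let $P(i,j)$ be the space of polynomials of degree less than $i$ in $z$ and less than $j$ in $w$, and let $P(j)=P(j,j)$.
Write $P_Y(i,j)$ for the space of their restrictions to a set $Y$, and put $\rk_j (Y) = \dim P_Y (j)$.
If $Y$ is the zero set of a squarefree polynomial of bidegree $(\alpha,\beta)$, then
\begin{equation}\label{f:Hilbert}
    \dim P_Y (i,j) = \beta i + \alpha j - \alpha \beta \quad \mbox{ for } i\ge \alpha,\ j\ge \beta \,,
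\end{equation}
and $\rk_j (Y) \le (\alpha+\beta) j$ for every $j$.
A curve $Y$ is {\it $r$--rich} for a set $A$ if $|A\cap Y| \ge r \deg Y$.
In this case, by (\ref{f:Bezout}), a polynomial from $P(j)$, $j\le r$, which vanishes on $A\cap Y$ vanishes on $Y$.

\bigskip

The following normalization is well known, see \cite{Kemnitz}.

\begin{lemma}
\label{l:normal}
An integer distance set of diameter at most $N$ is similar to an integer distance set which lies in the ring of integers of an imaginary quadratic field and in the disc $|z| \le 2N^2$.
\end{lemma}
\begin{proof}
We may assume that the set lies in $\C$ and contains $0$ and a positive integer $d \le N$.
For any two of its points $2\,{\rm Re}\, (z\overline{z'}) = |z|^2+|z'|^2-|z-z'|^2$ is an integer.
Hence $2d\, {\rm Re}\, z$ is an integer and ${\rm Im}\, z \cdot {\rm Im}\, z'$ is rational.
So all the numbers $2dz$ lie in one imaginary quadratic field, and their traces and norms are integers.
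\end{proof}

Let $S$ be normalized in this way and put $H=\log N$.
We identify $z\in S$ with $(z,\overline{z}) \in \C^2$, so that $\La (a,b)$ is a perfect square for all $a,b\in S$.
Therefore the reduction of $S$ modulo a prime ideal above an odd prime $p$ is a clique in $\overline{\F}_p^{\,2}$.
Reduction never increases $\rk_j$, and the next lemma shows that we can keep it from dropping much.

\begin{lemma}
\label{l:prime}
Let $S' \subseteq S$ be nonempty and let $R$ be a positive integer.
Then there are an odd prime $p$ with $RH \le t \ll RH$ and a prime ideal above it such that the reduction $A$ of $S'$ satisfies $\rk_R (A) \ge 0.9\, \rk_R (S')$.
\end{lemma}
\begin{proof}
Put $n=\rk_R (S') \le R^2$.
The matrix of values of the monomials of $P(R)$ on $S'$ has a nonzero minor $\Delta$ of order $n$.
It is an algebraic integer and $|\Delta| \le n^n (2N^2)^{2Rn}$, so $\log |\Delta|^2 \ll nRH$.
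If the rank drops by more than $n/10$ modulo a prime ideal above $p$, then $p$ divides the integer $|\Delta|^2$ more than $n/10$ times.
The sum of $\log p$ over such primes is thus $O(RH)$.
By Chebyshev's estimate they do not include all the primes of $[CRH, 2CRH]$ if $C$ is a large absolute constant.
\end{proof}

We write $X\ll Y$ for $X=O(Y)$, and $X \asymp Y$ if $X\ll Y \ll X$.

\section{First results}
\label{sec:fr}

Here and in the next two sections $\F$ has odd characteristic $p$.
We begin with an estimate of square--root strength, based on the auxiliary polynomial of Hanson and Petridis \cite{HP}.
It is this estimate which singles out lines and circles.

\begin{proposition}
\label{p:HP}
Let $A$ be a clique and let $e$ be an integer, $1\le e\le t/100$.
Let $(\alpha,\beta)$ be the sum of the bidegrees of some distinct curves, each of degree at most $e$ and $4\sqrt{et}$--rich for $A$.
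Then $\alpha,\beta \le 1$.
\end{proposition}
\begin{proof}
By symmetry suppose that $\beta \ge 2$.
Then among our curves there are $X$ and $Y$, both of positive degree in $w$, such that either $X\neq Y$, or $X=Y$ has degree at least two in $w$.
Put
$$
    r = \lceil 3\sqrt{et}\, \rceil \,, \qquad k = \lfloor t/(r-1) \rfloor + 1 \,, \qquad n = e(k+1) \,.
$$
Then $rk>t+k$, $t+k<p$, $n\le \sqrt{et} \le t$ and $n+2\le r$.

Let $(c_a)_{a\in A\cap Y}$ be any vector orthogonal to $P_{A\cap Y} (k+1)$, and let $\Phi (x) = \sum_a c_a \La (x,a)^{t+k}$.
For $b\in A$ and $i,j<k$, the coefficient of $(z-z_b)^i (w-w_b)^j$ in $\Phi$ is a multiple of
$$
    \sum_a c_a \La(b,a)^t (z_b-z_a)^{k-i} (w_b-w_a)^{k-j} = \sum_a c_a (z_b-z_a)^{k-i} (w_b-w_a)^{k-j} = 0 \,.
$$
So $\Phi$ has multiplicity at least $k$ at each point of $A$.
Since $rk>t+k$, it vanishes on $X$ by (\ref{f:Bezout}).

Let $\kappa=\F(X)$ and let $x=(z,w) \in \kappa^2$ be the generic point of $X$.
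As $e<p$, the field $\kappa$ is separable over $\F(z)$ and carries the derivation $\xi = d/dz$.
We have shown that the vector $(\La(x,a)^{t+k})_{a\in A\cap Y}$ lies in $\kappa \otimes P_{A\cap Y} (k+1)$.
This space is stable under $\xi$ and has dimension at most $n$.
Hence the derivatives of our vector of orders $0,1,\dots,n$ are dependent over $\kappa$.

On the other hand, regard $\La = \La(x,a)$ as a polynomial in $a$.
We have $\xi^i \La^{t+k} = \La^{t+k-i} M_i$, where $M_i \in \kappa \otimes P(i+1)$.
For $i\le n$ the polynomial $M_i$ is congruent modulo $\La$ to a nonzero scalar multiple of $(\xi \La)^i$.
By the choice of $X$ and $Y$, there is a point $o\neq x$ of $Y$ over $\overline{\kappa}$ with first coordinate $z$.
On $Y$ the function $\La$ has a simple zero at $o$, and $\xi \La$ takes there the value $w-w_o \neq 0$.
So $\La^{n+1-i} M_i$ has order exactly $n+1-i$ at $o$.
These $n+1$ elements of $\kappa \otimes P(n+2)$ are therefore independent on $Y$, and hence on $A\cap Y$.
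This contradicts the dependence found above.
\end{proof}

\section{On derivatives of products}
\label{sec:derivatives}

Fix $\eps \in (0,1/10)$.
In this section and the next one, implied constants depend only on $\eps$, the prime $p$ is large, and $r$ is an integer with
\begin{equation}\label{cond:r}
    t^{2/5+\eps} \le r \le t^{1/2} \,.
\end{equation}
Put $\sigma = \lceil 1/\eps \rceil + 1$, $s=2\sigma$ and
$$
    \la = \Big\lfloor \big( t^{1+\eps}/r^2 \big)^{1/(\sigma-1)} \Big\rfloor \,, \qquad
    R = 4 \lfloor r/(4\la) \rfloor \,, \qquad J = R \la^\sigma \,.
$$
As $p\to \infty$, we have $\la \to \infty$, $\la \le t^{\eps/5}$ and
\begin{equation}\label{f:parameters}
    R \asymp r/\la \,, \qquad J \asymp t^{1+\eps}/r = o(t) \,, \qquad J/R \le t^{1+2\eps}/r^2 \,, \qquad (J/R)^2 = o(r) \,.
\end{equation}

Let $Y_1,\dots,Y_s$ be varieties and let $A_l \subseteq Y_l$ be finite sets with the following properties.
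\begin{itemize}
\item[(a)] Each $Y_l$ is either the plane or a curve of bidegree $(\alpha_l,\beta_l)$ with $\deg Y_l \le r t^{-2\eps}$.
In the second case $\beta_l \ge \alpha_l/2$ if $l\le \sigma$, and $\alpha_l \ge \beta_l/2$ if $l>\sigma$.
\item[(b)] No nonzero element of $P_{Y_l} (r)$ vanishes on $A_l$.
\end{itemize}
The sets $A_l$ need not be cliques here.
For a curve $Y_l$ we have $\deg Y_l = o(R)$ and $J \deg Y_l = o(t)$.
Put
$$
    \psi_l (j) = \rk_j (Y_l) \,, \qquad \cP (j) = P_{Y_1}(j) \otimes \dots \otimes P_{Y_s} (j) \,, \qquad \Psi = \dim \cP (R) \,.
$$
By (\ref{f:Hilbert}), $\psi_l (j) \asymp \psi_l (R)$ whenever $j\asymp R$.

Our first lemma separates points of $A_l$ to an order which may be much larger than $R$.
It plays the part that the multiplicity bound of Guruswami and Kopparty \cite{GK} plays in \cite{Cochrane}.

\begin{lemma}
\label{l:separation}
Let $l\le \sigma$, $R\le L\le J/\la$, and let $E\subseteq \F$, $|E| \le 4s$.
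Then there is a set $A' \subseteq A_l$ with $|A'| \gg \la \psi_l (R)$ and $z_a \notin E$ for $a\in A'$, such that the following holds.
For every $a\in A'$ there is $e_a \in \F[z] \otimes P_{Y_l} (R)$, of degree $O(\la L)$ in $z$, with
$$
    e_a (z_a;a) = 1 \qquad \mbox{ and } \qquad (z-z_b)^{4L} \mid e_a (z;b) \quad \mbox{ for all } b\in A' \setminus \{a\} \,.
$$
\end{lemma}
\begin{proof}
Write $Y=Y_l$.
By (b) there is $A_0 \subseteq A_l$ such that the restriction map $P_Y (r,R/2) \to \F^{A_0}$ is bijective.
We have $|A_0| \ll \la \psi_l (R/4)$.
Counting linear conditions, we find a nonzero $v\in \F[z] \otimes P_Y (R/4)$, of degree $O(\la L)$ in $z$, such that $(z-z_a)^{4L}$ divides $v(z;a)$ for all $a\in A_0$.

Let $v_0 \in P_Y(R/4)$ be a nonzero coefficient of $v$.
By (a) the first coordinate is not constant on $Y$, so $h(a) = v_0 (a) \prod_{c\in E} (z_a-c)$ is a nonzero function on $Y$.
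Put $A' = \{ a\in A_0 : h(a) \neq 0 \}$.
The space $h\cdot P_Y (\lfloor r/2 \rfloor,R/4)$ is contained in $P_Y (r,R/2)$, so it restricts injectively to $A'$.
Hence, by (a) and (\ref{f:Hilbert}),
$$
    |A'| \ge \dim P_Y (\lfloor r/2 \rfloor,R/4) \gg \la \psi_l (R) \,.
$$

For $b\in A'$ let $n_b$ be the order of $v(z;b)$ at $z_b$, so that $4L \le n_b < p$.
The space
$$
    V = \bigoplus_{b\in A'} \F[z]/(z-z_b)^{n_b}
$$
has a basis indexed by the pairs $(b,j)$, $1\le j\le n_b$, namely $(z-z_b)^{n_b-j}$ in the summand $b$.
For $a\in A'$ let $\delta_a \in P(r,R/2)$ be equal to $1$ at $a$ and to $0$ at the other points of $A_0$.
For $1\le j\le n_a$ consider
$$
    \delta_a (z,w_b)\, \partial_z^j v(z;b) \,.
$$
As a function of $(z;b)$ it belongs to $\F[z] \otimes P_Y (R)$ and has degree $O(\la L)$ in $z$.
Its image in $V$ is a nonzero multiple of the basis vector $(a,j)$ plus a combination of basis vectors $(b,j')$ with $j'<j$.
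So these images span $V$, and a suitable linear combination gives $e_a$.
\end{proof}

Let $K=\F(z,w)$.
For $I=(a_1,\dots,a_l) \in A_1\times \dots \times A_l$ put
$$
    \La_I (x) = \prod_{k\le l} \La (x,a_k) \,, \qquad f_I (z) = \prod_{k\le l} (z-z_{a_k}) \,.
$$
Denote by $d_l (L,M)$ the dimension over $K$ of the span of the vectors
\begin{equation}\label{f:generators}
    \big( g(I)\, \partial_z^i \partial_w^j \La_I^{-t} \big)_{I} \,, \qquad g \in P_{Y_1}(R) \otimes \dots \otimes P_{Y_l} (R) \,, \quad i<L \,, \quad j<M \,.
\end{equation}
In particular, $d_0 (L,M) = 1$.

\begin{lemma}
\label{l:growth}
We have $d_s (J,J) \gg \Psi J^2/R^2$.
\end{lemma}
\begin{proof}
It is enough to show that for $1\le l\le \sigma$ and $R\le L\le J/\la$
\begin{equation}\label{f:step}
    d_l (\la L,M) \gg \la \psi_l (R)\, d_{l-1} (L,M) \,.
\end{equation}
Indeed, for $l>\sigma$ the same argument applies with $z$ and $w$ interchanged, and $s$ steps lead from $d_0 (R,R)$ to $d_s (J,J) \gg \la^{2\sigma} \Psi$.

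Put $d=d_{l-1} (L,M)$ and $K_0=\F(w)$.
Let $\cY$ be the $K_0$--span of the vectors (\ref{f:generators}) with $l-1$ factors and $i=0$.
Choose $d$ vectors $\partial_z^i y$, where $y\in \cY$, $i<L$, and $d$ indices $I$ which give a nonzero minor.
After multiplying the column $I$ by $f_I^{t+L}$, this minor becomes a polynomial $\Theta \in K_0[z]$ of degree at most $sLd$.

For $c\in \F$ let $\cI(c)$ consist of the chosen indices with $f_I (c) \neq 0$.
Let $d(c)$ be the rank over $K_0$ of the vectors
$$
    \big( \partial_z^i y_I (c) \big)_{I\in \cI(c)} \,, \qquad y\in \cY \,, \quad i<2L \,.
$$
There are $|\cI(c)|-d(c)$ independent vectors $(\gamma_I)_{I\in \cI(c)}$ over $K_0$ such that $\sum_I \gamma_I y_I$ vanishes at $c$ to order at least $2L$ for all $y\in \cY$.
By column operations, $\Theta$ vanishes at $c$ to order at least $L(|\cI(c)|-d(c))$.
Also $\sum_c (d-|\cI(c)|) \le sd$.
Hence $\sum_c (d-d(c)) \le 2sd$, and the set $E=\{ c : d(c)<d/2 \}$ has at most $4s$ elements.
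Take $A'$ and $e_a$ from Lemma \ref{l:separation}.

Let $a\in A'$ and $y\in \cY$.
By the Leibniz rule in $w$, there is a $K_0$--combination $\tilde{y}$ of the vectors (\ref{f:generators}) with $l$ factors, with $i=0$ and with $g$ independent of the last factor, such that
$\tilde{y}_{(I,a)} = (z-z_a)^{-t} y_I$ for all $I$.
For $0\le i<2L$ and $0\le n<(\la-4)L$ put
$$
    u = e_a \cdot \partial_z^{n+i} \prod_{h=0}^{i-1} \big( (z-z_a) \partial_z + t - h \big)\, \tilde{y} \,,
$$
where $e_a$ multiplies the coordinate $(I,b)$ by $e_a(z;b)$.

Consider the coordinates $(I,b)$ with $b\in A'$, $I\in \cI(z_b)$, and expand each of them at its own point $z=z_b$.
If $b\neq a$, then $u_{(I,b)}$ has a pole of order at most $t+n+2i-4L<t+n$.
If $b=a$, then the product over $h$ kills the first $i$ terms of the Laurent series of $\tilde{y}_{(I,a)}$.
So $u_{(I,a)}$ has a pole of order at most $t+n$, and the coefficient of $(z-z_a)^{-t-n}$ is
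$$
    (i-t)(i-t-1) \cdots (1-t-n) \cdot \partial_z^i y_I (z_a) \,.
$$
The scalar factor is nonzero, because $i<t$ and $t+n<p$.
Thus for each $n$ the coefficients of the poles of order $t+n$ span a space of dimension at least $\sum_{a\in A'} d(z_a) \ge |A'| d/2$.
It follows that all the vectors $u$ together span over $K_0$ a space of dimension at least $(\la-4) L |A'| d/2$.

On the other hand, every $u$ is a combination of the vectors which define $d_l (\la L,M)$, with coefficients from $K_0[z]$ of degree $O(\la L)$.
Such a combination is determined by some fixed $d_l (\la L,M)$ of its coordinates.
The coordinate $(I,b)$, multiplied by $f_{(I,b)}^{t+\la L}$, is a polynomial in $z$ of degree $O(\la L)$.
So the same dimension is $O(\la L\, d_l (\la L,M))$, and (\ref{f:step}) follows.
\end{proof}

Now we let the points $a_1,\dots,a_s$ vary.
The coordinate ring $\cA$ of $Y_1\times \dots \times Y_s$ is a domain containing $\cP(j)$.
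Denote the coordinates on $Y_l$ by $z_l, w_l$ and put
$$
    f = \prod_{l\le s} (z-z_l) \,, \qquad \tilde{f} = \prod_{l\le s} (w-w_l) \,, \qquad \La = f\tilde{f} \,.
$$
In the ring $(K\otimes \cA)[1/\La]$ consider the $K$--spaces
$$
    \cF (\rho,m) = {\rm span} \{ g\, \partial_z^i \partial_w^j \La^{-t} ~:~ g\in \cP(\rho),\ i,j<m \} \,, \qquad
    \cM (\rho,m) = K\otimes \cP (\rho) + \cF (\rho,m) \,.
$$
Their elements can be evaluated at the points of $\cI = A_1\times \dots \times A_s$, and evaluation commutes with $\partial_z$, $\partial_w$.
Note that
\begin{equation}\label{f:numerator}
    \La^{t+m} \cF (\rho,m) \subseteq K\otimes \cP (\rho+m) \,.
\end{equation}

\begin{proposition}
\label{p:independence}
We have $\dim \cM (R,J) \ll \Psi J^2/R^2$.
Further, there is $\eta = \eta (\eps) \in (0,1/4)$ such that for $\rho \le \eta R$, $m\le \eta J$ the sum defining $\cM (\rho,m)$ is direct, and no nonzero element of $\cM (\rho,m)$ vanishes on $\cI$.
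\end{proposition}
\begin{proof}
Call a pair $(l,l')$ {\it admissible} if $z_l$ and $w_{l'}$ are algebraically independent over $\F$.
For example, $(1,s)$ is admissible.
For such a pair let $b_{ll'} (j)$ be the dimension over $\F(z_l,w_{l'})$ of the span of $\cP(j)$, and let $b(j)$ be the sum of these numbers.
Suppose that $R/2 \le j\le R$.
Put $u_l=v_l=j$ if $Y_l$ is the plane, and $u_l=\beta_l$, $v_l=\alpha_l$ if it is a curve.
Then
\begin{equation}\label{f:b}
    b(j) = \sum_{l\neq l'} u_l v_{l'} \prod_{k\neq l,l'} \psi_k (j) + \sum_{l \,:\, Y_l = \F^2}\, \prod_{k\neq l} \psi_k (j) \,.
\end{equation}
In particular, $b(R) \ll \Psi/R^2$ and $b(R)-b(j) \ll (1-j/R) \Psi/R^2$.

First we bound the dimension from above.
Differentiating $f \partial_z \La^{-t} = -t f' \La^{-t}$, we express $f \partial_z^i \partial_w^j \La^{-t}$, $i\ge 1$, through derivatives with smaller $i$ and the same $j$.
The coefficients have degree at most one in each $z_l$ and do not involve the $w_l$.
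The same is true for $\tilde{f}$ and $j\ge 1$.
Consider the subspaces
$$
    U_l = (z-z_l) \cdot K\otimes P_{Y_l} (R-1,R) \,, \qquad V_l = (w-w_l) \cdot K\otimes P_{Y_l} (R,R-1)
$$
of $K\otimes P_{Y_l} (R)$.
Their codimensions are $u_l$ and $v_l$, taken at $j=R$.
The codimension of $U_l+V_l$ is $1$ for the plane.
For a curve it is $0$, because the equation of the curve belongs to $P(R)$ and does not vanish at the point $(z,w)$.

Add the derivatives to $\cF(R,J)$ in the order of increasing $i+j$.
A pair $(i,j)$ with $i,j\ge 1$ increases the dimension by at most the codimension of $\bigotimes_l U_l + \bigotimes_l V_l$ in $K\otimes \cP(R)$.
Choose in each factor a basis compatible with both $U_l$ and $V_l$.
A basis tensor outside this sum has a factor outside some $U_l$ and a factor outside some $V_{l'}$, so the codimension is at most $b(R)$ by (\ref{f:b}).
Similarly, a pair with exactly one zero entry contributes $O(\Psi/R)$.
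Hence
\begin{equation}\label{f:upper}
    \dim \cM (R,J) \le J^2 b(R) + O(\Psi J/R) \,,
\end{equation}
which gives the first assertion.

Next let $\Phi = g_0+\Phi_1$, where $g_0 \in K\otimes \cP(\rho)$ and $0\neq \Phi_1 \in \cF (\rho,m)$, with $\rho = \lfloor \eta R \rfloor$, $m = \lfloor \eta J \rfloor$.
Fix an admissible pair $(l,l')$.
Over the fraction field of $\cA$, expand $\Phi$ in powers of $z-z_l$, and then expand its lowest coefficient in powers of $w-w_{l'}$.
We claim that the leading term is a multiple of
\begin{equation}\label{f:leading}
    (z-z_l)^{-n} (w-w_{l'})^{-n'} \,, \qquad t/2 < n,n' \le t+m \,.
\end{equation}
Indeed, $\La$ is the product of $(z-z_l)(w-w_{l'})$ and a unit.
By (\ref{f:numerator}), $\La^{t+m} \Phi_1$ is a nonzero element of $K\otimes \cP(\rho+m)$.
Regard it as a function on $Y_l$, all other variables being adjoined to the ground field.
Its order along $z_l=z$ is at most $\rho+m$ for the plane and at most $(\rho+m) \deg Y_l$ for a curve, by B\'ezout's theorem.
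In both cases it is $o(t)$.
The lowest coefficient still has degrees less than $\rho+m$ in the remaining coordinates, so its order along $w_{l'}=w$ is $o(t)$ for the same reason.
Since $g_0$ has no pole, (\ref{f:leading}) follows.
In particular, $\Phi \neq 0$, and the sum is direct.

Finally, suppose that a nonzero $\Phi \in \cM(\rho,m)$ vanishes on $\cI$.
By (b) it has the form just considered.
For $g\in K\otimes \cA$ and an admissible pair, let $g|_{ll'}$ be the result of the substitution $z=z_l$, $w=w_{l'}$.
The product $\prod_{k\neq l} (z-z_k) \prod_{k\neq l'} (w-w_k)$ survives this substitution and is killed by all the others.
Multiplying such products by $\cP(R-\rho-1)$, we obtain a subspace $\cW \subseteq K\otimes \cP (R-\rho)$ of dimension $b(R-\rho-1)$, in which every nonzero $g$ has $g|_{ll'} \neq 0$ for some admissible pair.

All the elements
\begin{equation}\label{f:relations}
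    \sum_{i,j<J-m} g_{ij}\, \partial_z^i \partial_w^j \Phi \,, \qquad g_{ij} \in \cW \,,
\end{equation}
belong to $\cM (R,J)$ and vanish on $\cI$.
If not all $g_{ij}$ are zero, take the lexicographically largest $(i,j)$ with $g_{ij} \neq 0$, and a pair with $g_{ij}|_{ll'} \neq 0$.
By (\ref{f:leading}) and the inequality $t+m+J<p$, the term $(z-z_l)^{-n-i} (w-w_{l'})^{-n'-j}$ occurs in (\ref{f:relations}) with a nonzero coefficient.
So the elements (\ref{f:relations}) form a space of dimension $(J-m)^2 b(R-\rho-1)$.
In view of (\ref{f:upper}),
$$
    d_s (J,J) \le J^2 b(R) - (J-m)^2 b(R-\rho-1) + O(\Psi J/R) \ll (\eta + o(1))\, \Psi J^2/R^2 \,,
$$
with an implied constant independent of $\eta$.
For small $\eta$ this contradicts Lemma \ref{l:growth}.
\end{proof}

\section{Cliques and curves}
\label{sec:cliques}

The first part of the following result implies Theorem \ref{t:ff_intro}.

\begin{theorem}
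\label{t:ff}
Let $\eps \in (0,1/10)$, let $p$ be sufficiently large, and let an integer $r$ satisfy (\ref{cond:r}).
Let $A$ be a clique.

{\rm (i)} Some nonzero polynomial from $P(r)$ vanishes on $A$.

{\rm (ii)} Let $\cX$ be a nonempty set of curves which are $2r$--rich for $A$, and let $(\alpha,\beta)$ be the sum of their bidegrees.
Suppose that $\alpha/2 \le \beta \le 2\alpha$ and $\alpha+\beta \le r t^{-2\eps}$.
Then
$$
    \alpha+\beta \ll_\eps t^{1+2\eps} r^{-2} \,.
$$
\end{theorem}
\begin{proof}
We first choose the data of section \ref{sec:derivatives}.
In case (i) suppose that the assertion fails, and take $Y_l=\F^2$, $A_l=A$ for all $l$.

In case (ii), by the condition $\alpha/2 \le \beta \le 2\alpha$, we can choose $Y_1=\dots=Y_\sigma$ and $Y_{\sigma+1} = \dots = Y_s$ in $\cX$ so that (a) holds.
Remove from $\cX$ those of $Y_1$, $Y_s$ which have degree at most three, and call the rest $\cX'$.
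Let $A_l$ consist of the points of $A\cap Y_l$ which lie on no member of $\cX'$ of degree one.
At most $r\deg Y_l$ points are lost, so (b) holds.
By this choice no $\La_I$, $I\in \cI$, vanishes identically on a member of $\cX'$.

\medskip

{\it The auxiliary polynomials.}
Put $\rho = \lfloor \eta R/2 \rfloor$, $m=\lfloor \eta J/4 \rfloor$ and $q=\dim \cP(\rho) \asymp \Psi$.
Choose a basis $h_1,\dots,h_d$ of $\cF (\rho,m)$ among its generators, and a basis $g_1,\dots,g_q$ of $\cP(\rho)$.
Form the matrix with columns indexed by $I\in \cI$ and with two blocks of rows,
$$
    \big( \La_I^{t+m} h_k (I) \big)_{k\le d} \qquad \mbox{ and } \qquad \big( \La_I^{t+m} g_k (I) \big)_{k\le q} \,.
$$
By Proposition \ref{p:independence} its rank is $d+q$, and $d\ll \Psi J^2/R^2$.
The entries of the two blocks are polynomials of degree at most $sm$ and $s(t+m)$, respectively, in each of $z,w$.
Let $\Theta$ be any minor of order $d+q$, and let $\Theta_0$ be the greatest common divisor of the minors of order $d$ of the first block.

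Let $b\in A$ and let ${\mathfrak m}_b$ be its maximal ideal in $\F[z,w]$.
For every $I\in \cI$ we have
\begin{equation}\label{f:Taylor}
    \La_I^{t+m} \Big( 1 - \sum_{i+j<m} \frac{(z_b-z)^i (w_b-w)^j}{i!\, j!}\, \partial_z^i \partial_w^j \La_I^{-t} \Big) \in {\mathfrak m}_b^m \,.
\end{equation}
If $\La_I (b) \neq 0$, this is Taylor's formula, because $\La_I (b)^{-t} = 1$.
Otherwise suppose, say, that $f_I (z_b)=0$.
Then $\La_I^{t+m} \partial_z^i \partial_w^j \La_I^{-t}$ is divisible by $f_I^{m-i}$, and every term of (\ref{f:Taylor}) lies in ${\mathfrak m}_b^m$.

Multiplying (\ref{f:Taylor}) by $g_k (I)$, we see that all entries of the second block can be put into ${\mathfrak m}_b^m$ by subtracting $K$--combinations of rows of the first block.
This does not change $\Theta$.
By the Laplace expansion, $\Theta/\Theta_0$ is a polynomial and
\begin{equation}\label{f:multiplicity}
    \mult_b (\Theta/\Theta_0) \ge mq \qquad \mbox{ for all } b\in A \,.
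\end{equation}
By (\ref{f:parameters}), its degree in each variable is at most
\begin{equation}\label{f:degree}
    D = smd + s(t+m)q \ll \Psi (J^3/R^2 + t) = o(rmq) \,.
\end{equation}

\medskip

{\it Proof of} (i).
Take $\Theta \neq 0$.
Choose $B\subseteq A$, $|B|=r^2$, and $\delta_b \in P(r)$, $b\in B$, such that $\delta_b$ equals $1$ at $b$ and $0$ on the rest of $B$.
The polynomials $(z-z_b) \delta_b$, $(w-w_b) \delta_b$ and $1-\sum_b \delta_b$ belong to $P(r+1)$, and their common zero set is exactly $B$.
So a general linear combination of them is coprime to $\Theta/\Theta_0$.
Now (\ref{f:Bezout}) and (\ref{f:multiplicity}) give $r^2 mq \le 2rD$, contrary to (\ref{f:degree}).

\medskip

{\it A relation along a rich curve.}
We turn to (ii).
Let $X\in \cX'$ have equation $G$.
Let $\cO$ be the localization of $\F[z,w]$ at $(G)$, and let $\kappa=\F(X)$ be its residue field.
Put $\cR = (\cO \otimes \cA)[1/\La]$ and denote reduction modulo $G$ by a bar.
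Every $\La_I$ is a unit of $\cO$, so elements of $\cR$ take values in $\cO$ on $\cI$.
The ring $\cR/G\cR = (\kappa \otimes \cA)[1/\La]$ is a domain.

By (\ref{f:Bezout}), (\ref{f:multiplicity}) and (\ref{f:degree}), $G$ divides $\Theta/\Theta_0$ for every $\Theta$.
Replace the first block by a basis of the intersection of its row space with $\cO^{\cI}$.
Up to a unit, this divides all maximal minors by $\Theta_0$.
The new first block is independent modulo $G$, while the whole matrix is not.
Hence there are $g\in \cO \otimes \cP(\rho)$ with $\bar{g} \neq 0$ and $h\in \cF (\rho,m)$ such that
$$
    g(I)-h(I) \in G\cO \qquad \mbox{ for all } I\in \cI \,.
$$
By (b), $\bar{g}$ does not vanish on $\cI$, so $h\notin G\cR$.
Thus there is $\nu \ge 0$ with $G^\nu h \in \cR \setminus G\cR$.
Put $\Phi = G^\nu (g-h) \in \cM (\rho,m) \cap \cR$.
Then $\bar{\Phi}$ vanishes on $\cI$, and by (\ref{f:numerator})
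\begin{equation}\label{f:Phi_bar}
    \bar{\Phi} = g' + \La^{-t-m} g'' \,, \qquad g' \in \kappa \otimes \cP (\rho) \,, \quad 0\neq g'' \in \kappa \otimes \cP (\rho+m) \,.
\end{equation}

Assume that $z$ is not constant on $X$.
Otherwise we interchange $z$ with $w$ and $Y_1$ with $Y_s$ in what follows.
Since $\deg X<p$, the operator $\xi = \partial_z - (G_z/G_w) \partial_w$ is a derivation of $\cO$, and $\xi G=0$.
It acts on $\cR$, on $\kappa$ and on the separable closure of $\kappa$.
Over this closure $Y_1$ has $\beta_1$ distinct points with first coordinate $z$.
The point $(z,w)$ is among them only if $X=Y_1$, and then $\deg Y_1 \ge 4$ and $\beta_1 \ge 2$.
So $k\ge \beta_1/2$ of these points differ from $(z,w)$.

If $o$ is one of these $k$ points, then $\La$ has a simple zero along the divisor $\{o\} \times Y_2\times \dots \times Y_s$, with local equation $z-z_1$.
The order of $g''$ along it is at most $(\rho+m) \deg Y_1 = o(t)$.
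By (\ref{f:Phi_bar}), $\bar{\Phi}$ has there a pole of some order $n_o \in (t/2,t+m]$.
As $\xi (z-z_1)=1$, the function $\xi^i \bar{\Phi}$ has a pole of order exactly $n_o+i$ for all $i<m$.
Let
$$
    \cW = {\rm span} \{ 1,w_1,\dots,w_1^{k-1} \} \otimes P_{Y_2} (\rho) \otimes \dots \otimes P_{Y_s} (\rho) \,, \qquad \dim \cW \gg \Psi/R \,.
$$
No nonzero element of $\kappa \otimes \cW$ vanishes on all our $k$ divisors.
Looking at the largest $i$ in a linear relation, we conclude that the functions
\begin{equation}\label{f:tangential}
    u\, \xi^i \bar{\Phi} \,, \qquad u\in \cW \,, \quad i<m \,,
\end{equation}
span over $\kappa$ a space of dimension $m \dim \cW \gg \Psi J/R$.
All of them vanish on $\cI$.

\medskip

{\it A Wronskian in the plane.}
For $1\le j\le 4m$ let $\cF_j$ be the $K$--span of the generators
\begin{equation}\label{f:total}
    u\, \partial_z^i \partial_w^{i'} \La^{-t} \,, \qquad u\in \cP (2\rho) \,, \quad i+i'<j \,,
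\end{equation}
and put $d(j) = \dim \cF_j$.
We call $i+i'$ the order of the generator.
Let $d_X (j) \le d(j)$ be the rank over $\kappa$ of the values of these generators on $\cI$, reduced modulo $G$.

The intersection of $K\otimes \cP(2\rho) + \cF_j$ with $\cR$ is a free $\cO$--module of rank at most $d(j)+\Psi$.
It contains the generators (\ref{f:total}), and for $j\ge 3m$ its reduction contains the functions (\ref{f:tangential}).
Since $J/R\to \infty$, it follows that
\begin{equation}\label{f:defect}
    d(j) - d_X (j) \gg \Psi J/R \qquad \mbox{ for } 3m\le j\le 4m \,.
\end{equation}

Put $n=d(4m)$.
Choose a basis of $\cF_{4m}$ among the generators so that, for each $j$, exactly $d(j)$ of its members have order less than $j$.
By Proposition \ref{p:independence}, the matrix of their values on $\cI$ has a nonzero minor of order $n$.
Multiplying its column $I$ by $\La_I^{t+4m}$, we get a nonzero polynomial $W$, which does not depend on $X$, with
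\begin{equation}\label{f:W}
    \deg W \ll nm \ll \Psi J^3/R^2 \,.
\end{equation}

Let $x_0 \in \F^2$ be a general point of $X$.
The multiplicity of $W$ at $x_0$ equals the power of $G$ dividing $W$, and the factors $\La_I$ do not vanish at $x_0$.
To the column $I$ attach the family of germs $u(I) \La_I^{-t}$, $u\in \cP(2\rho)$, at $x_0$.
The $\F$--combinations of columns for which all these germs vanish to order at least $j$ form a subspace of codimension at most $d_X (j)$.
So after column operations over $\F$ the columns have orders of vanishing with sum at least $\sum_{j\le 4m} (n-d_X (j))$.
The orders of the generators in the rows add up to $\sum_{j\le 4m} (n-d(j))$.
Each differentiation lowers the order of vanishing by at most one.
Therefore, by (\ref{f:defect}),
$$
    \mult_{x_0} W \ge \sum_{j\le 4m} \big( d(j) - d_X (j) \big) \gg \Psi J^2/R \,.
$$
This holds for every $X\in \cX'$.
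Comparing with (\ref{f:W}) and using (\ref{f:parameters}), we obtain
$$
    \alpha+\beta \le 6 + \sum_{X\in \cX'} \deg X \ll J/R \le t^{1+2\eps} r^{-2} \,.
$$
The theorem is proved.
\end{proof}

\section{The proof of the main result}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Normalize $S$ by Lemma \ref{l:normal} and regard it as a subset of $\C^2$.
Fix $\delta \in (0,1/10)$.
We shall apply Theorem \ref{t:ff} with $\eps=\delta/10$, and we may assume that $H=\log N$ is large in terms of $\delta$.
Implied constants depend only on $\delta$, and $R$ is now a free integer parameter.

Put $r_0=\lceil H^{2/3+\delta} \rceil$ and apply Lemma \ref{l:prime} to $S$ with $R=2r_0$.
Then $t\asymp H^{5/3+\delta}$, so $r_0$ satisfies (\ref{cond:r}).
By Theorem \ref{t:ff}\,(i), some nonzero $G\in P(r_0)$ vanishes on the reduction $A$, and so does the whole space $G\cdot P(r_0)$.
Hence
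$$
    0.9\, \rk_{2r_0} (S) \le \rk_{2r_0} (A) \le 3r_0^2 \,,
$$
and $\rk_{2r_0} (S) < 4r_0^2$.
Thus $S$ is covered by a family ${\mathcal Z}$ of complex curves of total degree at most $4r_0$.

Let $R\ge H^{2/3+2\delta}$, and let $X_R$ be the union of the members of ${\mathcal Z}$ which are $R$--rich for $S$.
Suppose that such a member has equation $G(z,w)$ of bidegree $(\alpha,\beta)$.
Its points from $S$ also satisfy $\overline{G} (w,z) = 0$, where the bar conjugates the coefficients.
There are more than $\alpha^2+\beta^2$ of them, so by (\ref{f:Bezout}) the two polynomials are proportional.
In particular, $\alpha=\beta$.
So the equation of $X_R$ has some bidegree $(e_R,e_R)$, where $e_R \le 2r_0 = o(R)$.

Suppose that $e=e_R>0$.
By richness and (\ref{f:Hilbert}),
$$
    \rk_R (S\cap X_R) = 2eR-e^2 \ge 1.9\, eR \,.
$$
Lemma \ref{l:prime} gives a prime with $RH\le t\ll RH$ such that the reduction $A$ of $S\cap X_R$ has $\rk_R (A) \ge 1.7\, eR$.
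Since $\rk_{e+1}$ does not increase under reduction, a nonzero polynomial from $P(e+1)$ vanishes on $A$.
Those of its components which are not $(R/10)$--rich for $A$ contain at most $0.2\, eR$ points of $A$ in total.
Let $\cX$ be the set of the other components and let $(\alpha,\beta)$ be the sum of their bidegrees.
Then $\rk_R (A) \le 0.2\, eR + (\alpha+\beta) R$, and hence
\begin{equation}\label{f:reduced_curves}
    \alpha, \beta \le e_R \,, \qquad \alpha+\beta \ge 3e_R/2 \,.
\end{equation}

First let $R\le H$ and $r=\lfloor R/20 \rfloor$.
Then $t\ll H^2$, condition (\ref{cond:r}) holds, and $\alpha+\beta \le 4r_0 \le rt^{-2\eps}$.
By (\ref{f:reduced_curves}) we also have $\alpha/2 \le \beta \le 2\alpha$.
So Theorem \ref{t:ff}\,(ii) gives
\begin{equation}\label{f:e_R}
    e_R \ll t^{1+2\eps} R^{-2} \ll H^{1+\delta}/R \qquad \mbox{ for } H^{2/3+2\delta} \le R\le H \,.
\end{equation}

Next let $R=R_1=\lceil H^{1+2\delta} \rceil$.
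By (\ref{f:e_R}) and monotonicity, $e = e_{R_1} \ll H^\delta$.
Hence $2e\le t/100$ and $\sqrt{et} \ll H^{1+3\delta/2} = o(R_1)$.
So Proposition \ref{p:HP} applies to $\cX$, with $2e$ in place of $e$.
Together with (\ref{f:reduced_curves}) it gives $e_{R_1} \le 1$.
Thus $X_{R_1}$ is either empty, or a single curve of bidegree $(1,1)$ whose equation is proportional to its conjugate.
Such an equation can be written as $c_1 zw + c_2 z + \overline{c_2} w + c_3 = 0$ with real $c_1$, $c_3$.
Therefore $S\cap X_{R_1}$ lies on a line or a circle.

It remains to count the points on the other members of ${\mathcal Z}$.
Put $R_0 = \lceil H^{2/3+2\delta} \rceil$.
The members which are not $R_0$--rich contain at most $4r_0 R_0 \ll H^{4/3+3\delta}$ points of $S$.
For $R=2^i R_0 \le H$, those which are $R$--rich but not $2R$--rich contain at most $4Re_R \ll H^{1+\delta}$ points by (\ref{f:e_R}), and there are $O(\log H)$ such $R$.
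Those which are $\lfloor H \rfloor$--rich but not $R_1$--rich contain $O(H^\delta R_1)$ points.
Altogether
$$
    |S\setminus X_{R_1}| \ll H^{4/3+3\delta} + H^{1+\delta} \log H + H^{1+3\delta} \ll H^{4/3+3\delta} \,.
$$
Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

A set in general position has at most three points on any line or circle, so we also obtain Corollary \ref{c:general}.

\section{Concluding remarks}

The exponent $4/3$ comes only from the members of ${\mathcal Z}$ which are not $R_0$--rich.
Apart from one line or circle, all the others contain together $O(H^{1+3\delta})$ points.
The threshold $R_0$ is in turn dictated by the exponent $2/5$ in (\ref{cond:r}).
It appears in (\ref{f:degree}), where we need both $rJ$ to exceed $t$ and $(J/R)^2$ to be smaller than $r$, while $R\le r$.
It would be interesting to know whether the degree in Theorem \ref{t:ff_intro} can be lowered to $p^{o(1)}$.

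\end{document}
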